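\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\hol}{hol}
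\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Uniform Spectral Gaps and Effective Counting on Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponent in the effective Eskin--Masur theorem is governed by the spectral gap of a locus of translation surfaces. Avila and Gou\"ezel asked whether this gap is uniform over the loci in a fixed moduli space. We prove uniformity for two infinite classes. The first consists of the closed orbits of torus covers of fixed degree with two branch points, so the orbit graphs of these square-tiled surfaces are expanders. The second consists of the loci of simply branched torus covers of fixed genus and arbitrary degree, and of the eigenform loci in genus two. In genus two it follows that the gap can degenerate only along closed orbits whose discriminant tends to infinity.
\end{abstract}

\maketitle

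\section{Introduction}

The purpose of this paper is to make the effective counting theorem of Nevo, R\"uhr and Weiss \cite{NRW} uniform over infinite families of orbit closures. We first recall the setting. A \emph{translation surface} $\x$ is a closed surface glued from finitely many plane polygons by translations. A \emph{saddle connection} is a straight segment on $\x$ which joins two cone points and meets no others. The surfaces of area one with given cone angles form a \emph{stratum}, on which $G=\SL_2(\R)$ acts. By \cite{EMi,EMM}, each orbit closure $\cL$ is a linear suborbifold carrying a natural ergodic probability measure. Following \cite{NRW}, we call it a \emph{locus}.

Let $N(T,\x)$ be the number of saddle connections of length at most $T$. Eskin and Masur \cite{EMa} proved that it is asymptotic to $cT^2$ for almost every $\x\in\cL$. By \cite[Thm.~1.2]{NRW}, for almost every $\x\in \cL$ and every $g\in G$,
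\begin{equation}\label{eq:count}
N(T,g\x)=cT^2+O_{\x,g}\big(T^{2(1-\kappa)}\big),\qquad \kappa=\frac{\lambda}{17(\lambda+1)} .
\end{equation}
Here $\lambda$ is any positive number smaller than the size $\lambda_\cL$ of the spectral gap of $L^2_0(\cL)$. The same exponent works for sectors and for other configurations. The positivity of $\lambda_\cL$ is due to Avila, Gou\"ezel and Yoccoz \cite{AGY} for strata, and to Avila and Gou\"ezel \cite{AG} in general. Their proofs give no comparison between different loci.

A stratum contains infinitely many loci, so one would like to know whether a single $\kappa$ serves for all of them. We say that a family of loci has a \emph{uniform spectral gap} if $\inf\lambda_\cL>0$. Uniformity fails if the genus is unbounded \cite{AG,MW}, and \cite[\S1]{AG} raises the question for a fixed moduli space. For closed orbits of square-tiled surfaces it is a question about finite graphs. The \emph{orbit graph} of such a surface, normalized so that its relative periods generate $\Z^2$, is the Schreier graph of its $\SL_2(\Z)$-orbit. McMullen conjectured that the orbit graphs in $\cH(2)$ are expanders (see \cite{JM}). Selberg's theorem \cite{Se} handles families with congruence Veech groups, and Magee \cite{Mag} obtained a uniform gap for congruence covers of a stratum. We know of no earlier uniform bound for infinitely many loci in one stratum outside the congruence setting.

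In what follows, $f\ll g$ and $f=O(g)$ both mean $|f|\le Cg$, and $f\asymp g$ means $f\ll g\ll f$. Constants may depend on an arbitrarily small exponent $\eps>0$. We write $\T=\R^2/\Z^2$. Our first result concerns closed orbits.

\begin{theorem}\label{thm:closed}
Fix $d$. The closed orbits generated by the degree $d$ covers of $\T$ which are unramified outside the origin and one other rational point have a uniform spectral gap. Equivalently, the orbit graphs of these square-tiled surfaces form a family of expanders.
\end{theorem}

For each $d\ge2$ this includes infinitely many closed orbits in $\cH(1,1)$, namely those studied by Duryev \cite{Du}. We deduce the theorem from a statement about one square-tiled surface: the finite orbits of its affine group form a family of expanders (Theorem \ref{thm:general}). For the torus, this is Selberg's theorem. For the action of the affine group on the whole surface, see \cite{JS}.

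Our second result lets the degree grow. A cover of a torus is \emph{primitive} if it is surjective on first homology. In the principal stratum of genus $\gen$, let $\mathcal T_{\gen,d}$ be the locus of primitive degree $d$ covers of flat tori. In $\cH(1,1)$, let $\cE_D$ be the locus of eigenforms for real multiplication of discriminant $D$ \cite{Mc3}, so that $\cE_{d^2}=\mathcal T_{2,d}$.

\begin{theorem}\label{thm:rel}
For each $\gen\geq2$, the loci $\mathcal T_{\gen,d}$, $d\ge3$, have a uniform spectral gap. So do the eigenform loci $\cE_D$, as $D$ ranges over all discriminants.
\end{theorem}

Together with McMullen's classification, the two theorems give:

\begin{corollary}\label{cor:genus2}
Let $\cL_n$ be loci in genus two with $\lambda_{\cL_n}\to0$. Then all but finitely many of them are closed orbits, and their discriminants tend to infinity.
\end{corollary}

\begin{corollary}\label{cor:count}
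There is an absolute constant $\kappa>0$ such that \eqref{eq:count} holds for almost every surface in every genus two locus which is not a closed orbit. For each $\gen$, one exponent works for almost every surface in all the loci $\mathcal T_{\gen,d}$. For each $d$, one exponent works for every surface in all the orbits of Theorem \ref{thm:closed}.
\end{corollary}

We do not answer the question of Avila and Gou\"ezel in full. The bound in Theorem \ref{thm:closed} depends on $d$, and McMullen's conjecture for $\cH(2)$ remains open.

\subsection{Ingredients of the proofs}
Theorem \ref{thm:closed} concerns covers of bounded degree of the congruence graphs formed by the torsion points $\T[n]$. An expander can have a double cover which is not an expander, so the particular covers must be used. The method of Sarnak and Xue \cite{SX} plays a count of lattice points against the multiplicity of a small eigenvalue. Our graphs have too little symmetry for this. We create multiplicity by tensoring with the regular representation of $\SL_2(\Z/n\Z)$, but the count then gives exactly the trivial bound. The new ingredient is cancellation in the trace of a typical $\gamma\in\Gamma(n)$ on the fibers above $\T[n]$.

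The Lefschetz formula expresses this trace as an average of traces of matrix products. The factors are instances of the spectral cocycle of Bufetov and Solomyak \cite{BS} (see also \cite{Fo}). We cut the product into three pieces, and bound two of them in mean square and the third uniformly. This pattern is borrowed from work on sums of digits in arithmetic progressions \cite{FM}. The count requires $\|\gamma\|>n^3$ and the cancellation requires $\|\gamma\|<n^4$, so we work at size $n^{7/2}$.

For Theorem \ref{thm:rel} we move almost invariant functions to a homogeneous space. First we show that they are almost invariant under moving the zeros. If these motions formed an action of $\R^2$, this would be relative property (T) for $G\ltimes\R^2$. They do not, because zeros collide. We therefore apply Burger's argument \cite{Bu} only at high frequencies, using a defect measure in the spirit of \cite{Ge}. Next, the connectedness theorem of Calsamiglia, Deroin and Francaviglia \cite{CDF} shows that our functions depend, asymptotically, only on absolute periods. They then give almost invariant functions on closed orbits in $\Sp_{2\gen}(\Z)\backslash\Sp_{2\gen}(\R)$, where uniform gaps are known. The transfer of dynamical properties along the period map is an idea of \cite{Mc4,CDF}. We extend it to spectral gaps.

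\section{Preliminaries}

Throughout, $\Gamma=\SL_2(\Z)$, $\Gamma(n)$ is its principal congruence subgroup, $K=\mathrm{SO}(2)$ and $a_t=\operatorname{diag}(e^t,e^{-t})$. The norm of an element of $\Gamma$ is the largest absolute value of its entries.

\subsection{Uniform spectral gaps}\label{sec:gaps}
Unit vectors $f_n$ in unitary representations $\pi_n$ of a locally compact group are \emph{almost invariant} if $\|\pi_n(g)f_n-f_n\|\to0$ uniformly on compact sets. A family of representations has a \emph{uniform spectral gap} if no sequence of its members contains almost invariant vectors.

For $G$, this holds if and only if the spectrum of the hyperbolic Laplacian on $K$-invariant vectors is uniformly bounded away from zero. It is also equivalent to a common decay rate $e^{-\lambda t}$ for the matrix coefficients of $a_t$ on $K$-eigenvectors \cite[\S3.1]{NRW}. The number $\lambda_\cL$ is the supremum of such rates for $L^2_0(\cL)$, so this definition agrees with the one above.

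A family of representations of $\Gamma$ has a uniform gap if and only if the induced representations of $G$ do (apply \cite[III.1.11]{Mar} to the direct sum). This gives the equivalence in Theorem \ref{thm:closed}.

\subsection{Loci and isolation}
We will use the following results of Eskin, Mirzakhani and Mohammadi.

\begin{theorem}[\cite{EMi}, {\cite[Props.~2.13, 2.16]{EMM}}]\label{thm:EMM}
A connected stratum $\cH$ contains countably many loci, and their measures are the only ergodic $G$-invariant probability measures on $\cH$. Let $\cM\subsetneq\cH$ be a locus or the empty set. There are a $K$-invariant function $u:\cH\to[1,\infty]$ and $b>0$ with the following properties.
\begin{enumerate}
\item $u=\infty$ exactly on $\cM$, and the sets $\{u\le B\}$ are relatively compact in $\cH\sm\cM$.
\item $u(g\x)\asymp u(\x)$, uniformly for $g$ in a compact set.
\item For each $c\in(0,1)$ there is $t>0$ with $\int_K u(a_tk\x)\,dk\le cu(\x)+b$ for all $\x$.
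\end{enumerate}
\end{theorem}

\subsection{Counting in congruence classes}
For $z,z'\in\bH$ at distance $\varrho$, let $k_B(z,z')$ be the area of the intersection of the discs of radius $\log B$ around them. This is a positive definite kernel. It vanishes for $\varrho>2\log B$, and
\begin{equation}\label{eq:kernel}
k_B(z,z')\ll Be^{-\varrho/2},\qquad k_B(z,z')\gg1\ \text{ if }\varrho\le2\log B-2 .
\end{equation}
For $z$ in a compact set and $z'=\gamma z$ we have $e^{\varrho/2}\asymp\|\gamma\|$. The next lemma is essentially the count in \cite{SX}.

\begin{lemma}\label{lem:count}
Let $n\ge3$ and $B\ge1$.
\begin{enumerate}
\item Each $\gamma\in\Gamma(n)$ has $\tr\gamma\equiv2\bmod n^2$. The number of $\gamma\in\Gamma(n)$ with $\|\gamma\|\le B$ and a given trace is $\ll B^\eps(1+B/n)$.
\item Each coset of $\Gamma(n)$ has $\ll B^\eps(B+B^2/n^3)$ elements of norm at most $B$.
\end{enumerate}
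\end{lemma}

\begin{proof}
If $\gamma=I+nM$, then $\det\gamma=1$ gives $\tr\gamma-2=-n^2\det M$. Given the trace, there are $O(1+B/n)$ choices for the diagonal. If the product of the diagonal entries is not $1$, the divisor bound leaves $O(B^\eps)$ choices for the other entries. The remaining diagonals, at most two, give $O(1+B/n)$ matrices. This proves (1).

Summing over traces and over dyadic ranges of $\|\gamma\|$, we get
\[
\sum_{\gamma\in\Gamma(n)}k_B(i,\gamma i)\ll B^\eps(B+B^2/n^3).
\]
The kernel $\sum_{\gamma\in\Gamma(n)}k_B(z,\gamma z')$ is positive definite. Since $\Gamma(n)$ is normal, its value at $(hi,hi)$ is the same for all $h\in\Gamma$. By Cauchy--Schwarz its value at $(i,hi)$ obeys the same bound. Now (2) follows from \eqref{eq:kernel}, after multiplying $B$ by a constant.
\end{proof}

\subsection{Positive words}
We consider words in $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. A \emph{run} is a maximal power of one letter in a word. A word is \emph{reduced} if its first and last letters differ. We need three classical facts from the theory of continued fractions.
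\begin{enumerate}
\item[(W1)] Every hyperbolic element of $\Gamma$ is conjugate in $\Gamma$ to $\pm w$ for a reduced word $w$.
\item[(W2)] If the last letter of $w$ differs from the first letter of $w'$, then $\|w\|\|w'\|\le\|ww'\|\le2\|w\|\|w'\|$. If $w$ is reduced, then $\|w\|\le\tr w\le2\|w\|$.
\item[(W3)] Let $w$ be reduced, with all runs of length at most $A$. The angle between its eigenlines is at least $\pi/4$. If $(j^+,j^-)$ are the coordinates with respect to unit expanding and contracting eigenvectors, then $|j^+j^-|\gg1/A$ for all nonzero $j\in\Z^2$.
\end{enumerate}
For (W2), note that the last letter of a word determines its dominant column, and the first letter its dominant row. The bound in (W3) is Perron's formula for the minimum of a binary form \cite[Ch.~1]{CF}. By (W3), a box $\{|j^+|\le B_1,\ |j^-|\le B_2\}$ can be cut into $O(1+AB_1B_2)$ boxes with at most one lattice point each. Hence
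\begin{equation}\label{eq:box}
\#\{j\in\Z^2:|j^+|\le B_1,\ |j^-|\le B_2\}\ll1+AB_1B_2 .
\end{equation}
By (W1), (W2) and Lemma \ref{lem:count}(1), for $n\ge3$,
\begin{equation}\label{eq:classes}
\#\{\text{$\Gamma$-conjugacy classes in $\Gamma(n)$ with }2<|\tr\gamma|\le B\}\ll B^{2+\eps}/n^3 .
\end{equation}

Put $w_*=(LR)^3$. Call a word \emph{$B$-minimal} if its norm is at least $B$, and deleting its last run leaves a word of norm less than $B$.

\begin{lemma}\label{lem:deviation}
There is $c_1>0$ such that for $A,B\ge2$, the number of $B$-minimal words with runs of length at most $A$ and with fewer than $c_1\log B$ disjoint copies of $w_*$ is $\ll A^2B^{2-c_1}$.
\end{lemma}

\begin{proof}
Fix the first letter. A word with run lengths $a_1,\dots,a_k$ has norm $q_k$, the denominator of the continued fraction $[0;a_1,\dots,a_k]$. Attach to it the interval of $x\in(0,1)$ whose expansion begins this way. For $B$-minimal words with runs of length at most $A$, these intervals are disjoint and have length $\gg(AB)^{-2}$. So it suffices to show that the intervals of the words in question have total length $\ll B^{-c_1}$.

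Choose $x$ uniformly. Given the preceding partial quotients, the next one equals $a$ with probability $\asymp a^{-2}$. Since $q_k\le\prod(a_i+1)$, the expectation of $q_k^{1/2}$ is at most $C^k$. Hence for $k_0=\lfloor c\log B\rfloor$ with $c$ small, $q_{k_0}\ge B$ has probability at most $B^{-1/4}$.

Divide the first $k_0$ partial quotients into blocks of seven. Given the preceding ones, a block consists of ones with probability at least some $p>0$, and then it yields a copy of $w_*$. By Azuma's inequality, the probability that fewer than $pk_0/14$ blocks do so is exponentially small in $k_0$.
\end{proof}

\section{Traces on torsion points}\label{sec:traces}

Let $\T^\circ=\T\sm\{0\}$. Let $V$ be a flat unitary vector bundle over $\T^\circ$, with an action of $\Gamma$ by flat unitary maps covering the linear action. We assume:
\begin{equation}\label{eq:hyp}
\text{the holonomy group of $V$ has no common eigenvector.}
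\end{equation}
Constants in this section and the next may depend on $V$. The group $\Gamma$ acts on
\[
E_n=\bigoplus_{0\ne y\in\T[n]}V_y .
\]
An element of $\Gamma(n)$ preserves each summand, and its trace is trivially $O(n^2)$.

\begin{proposition}\label{prop:trace}
There is $c_2>0$ with the following property. Let $n\ge3$, let $\gamma=\pm w_0w_1w_2\in\Gamma(n)$ and let $t=|\tr\gamma|$. Suppose that:
\begin{enumerate}
\item $w_0w_1w_2$ is reduced, its runs have length at most $A$, and each $w_i$ is a nonempty union of runs;
\item $\|w_1\|\geq t/n^2$ and $\|w_2\|\ge t/n^2$;
\item $w_0$ contains $r$ disjoint copies of $w_*$.
\end{enumerate}
Then $|\tr(\gamma|E_n)|\ll1+Ae^{-c_2r}n^2$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The twisted matrices.}
The surface $\T^\circ$ retracts onto a rose with a horizontal loop $a$ and a vertical loop $b$. Since $\operatorname{Out}(F_2)=\operatorname{GL}_2(\Z)$, the maps $L$ and $R$ are homotopic to the cellular maps
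\[
\sigma_L:(a,b)\mapsto(ab,b),\qquad\sigma_R:(a,b)\mapsto(a,ab),
\]
and $-I$ is homotopic to the map reversing both loops. A word $w$ gives a composition $\sigma_w$. The words $\sigma_w(a)$ and $\sigma_w(b)$ are Christoffel words \cite[Ch.~3]{BLRS}. As lattice paths starting at $0$, they stay within distance $\sqrt2$ of the segments from $0$ to the two columns of $w$.

For a unitary character $\chi$ of $\Z^2$, let $\C_\chi$ be the flat line bundle on $\T$ with holonomy $\chi$. Each $h\in\Gamma$ lifts to a map $\C_{\chi\circ h}\to\C_\chi$, given by $(x,\zeta)\mapsto(hx,\zeta)$ on $\R^2\times\C$. Transport these lifts and the lifts to $V$ along the homotopies. Then multiply by a scalar of modulus one, so that the map on the line bundles is the identity at the vertex of the rose. On cellular one-chains we obtain
\[
J_w(\chi):C_1(V\otimes\C_{\chi\circ w})\to C_1(V\otimes\C_\chi),\qquad J_{ww'}(\chi)=J_w(\chi)J_{w'}(\chi\circ w).
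\]
This is a $2\times2$ block matrix indexed by $a,b$. Its $(x',x)$ block is
\begin{equation}\label{eq:block}
\sum_{p}\chi(p)\hol_V(p)\,U_w .
\end{equation}
Here $p$ runs over the prefixes of $\sigma_w(x)$ which are followed by the letter $x'$, and $U_w$ is a unitary operator independent of $p$ and $\chi$. The number of terms is the matrix entry $w_{x'x}$. The matrix for $-I$ is unitary.

\medskip
\textbf{Step 2. The Lefschetz formula.}
Write $\gamma=I+nM$. The map $y\mapsto(\gamma-I)\tilde y$, where $\tilde y\in\R^2$ lifts $y$, identifies $\Fix(\gamma)\subset\T$ with $\Z^2/(\gamma-I)\Z^2$. It takes $\T[n]$ to $M\Z^2/(\gamma-I)\Z^2$. Let $\cX$ be the finite group of characters which are trivial on $M\Z^2$. By orthogonality,
\[
\tr(\gamma|E_n)=\frac1{|\cX|}\sum_{\chi\in\cX}\ \sum_{0\ne y\in\Fix(\gamma)}\chi\big((\gamma-I)\tilde y\big)\tr(\gamma|V_y).
\]
Each $\chi\in\cX$ satisfies $\chi\circ\gamma=\chi$, and the summand is the trace of $\gamma$ on the fiber of $V\otimes\C_\chi$ at $y$.

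Compactify $\T^\circ$ by the circle of directions at $0$. The Lefschetz formula with local coefficients \cite{Hu} equates the sum of the traces at the fixed points, weighted by their indices, with the alternating sum of the traces on cellular chains. The interior fixed points all have the same index $\pm1$. There are at most four boundary fixed points, of index $0$ or $\pm1$. These points and the zero-chains contribute $O(1)$. Hence
\begin{equation}\label{eq:lefschetz}
|\tr(\gamma|E_n)|\ll1+\frac1{|\cX|}\sum_{\chi\in\cX}\|J_{w_0}(\chi)\|\,\|J_{w_1}(\chi\circ w_0)\|\,\|J_{w_2}(\chi\circ w_0w_1)\| .
\end{equation}

\medskip
\textbf{Step 3. A uniform bound for the first factor.}
Both $\sigma_{w_*}(a)$ and $\sigma_{w_*}(b)$ begin with $ababba$. In this word, consecutive occurrences of $a$ are joined by the paths $ab$ and $abb$. Consecutive occurrences of $b$ are joined by $ba$ and $b$. Each of these two pairs generates $\pi_1(\T^\circ)$.

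Suppose that for $w=w_*$ the norm of the sum \eqref{eq:block} equals the number of its terms. Then there is a unit vector which all the terms send to the same vector $v$. This $v$ is an eigenvector for the holonomy along each path joining consecutive occurrences of $x'$, contradicting \eqref{eq:hyp}. Since the group of characters is compact, there is $c_2>0$ such that each block of $J_{w_*}(\chi)$ has norm at most $e^{-c_2}(w_*)_{x'x}$, for all $\chi$. For any word $w$, each block of $J_w(\chi)$ has norm at most $w_{x'x}$. The product formula now gives
\begin{equation}\label{eq:sup}
\sup_\chi\|J_{w_0}(\chi)\|\ll e^{-c_2r}\|w_0\| .
\end{equation}

\medskip
\textbf{Step 4. Mean square bounds for the other factors.}
Let $\cP\subset\Z^2$ be the set of vertices of the two paths $\sigma_{w_1}(a)$ and $\sigma_{w_1}(b)$. Then $|\cP|\ll\|w_1\|$, and
\[
J_{w_1}(\chi)=\sum_{j\in\cP}\chi(j)J_j,\qquad\|J_j\|\ll1,
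\]
with $J_j$ independent of $\chi$. As $\chi$ runs over $\cX$, the character $\chi\circ w_0$ runs over the annihilator of $M'\Z^2$, where
\[
M'=w_0^{-1}Mw_0=(\pm w'-I)/n,\qquad w'=w_1w_2w_0 .
\]
By Parseval's identity and Cauchy--Schwarz, the average of $\|J_{w_1}(\chi\circ w_0)\|^2$ over $\cX$ is $\ll\|w_1\|F$. Here $F$ is the largest number of points of $\cP$ in one coset of $M'\Z^2$.

The word $w'$ is reduced, and we use its coordinates $(j^+,j^-)$ from (W3). Its unit expanding eigenvector $e$ is a combination of the columns of $w_1$ with nonnegative coefficients, and these coefficients are at most $1$. As $\det w_1=1$, the exterior product of $e$ with either column has absolute value at most $1$. By Step 1, it follows that
\[
\cP-\cP\subset\{|j^+|\ll\|w_1\|,\ |j^-|\ll1\}.
\]
Since $t\geq n^2-2\ge7$, the eigenvalues of $M'$ have absolute values $\asymp t/n$ and $\asymp1/n$. So $M'j\in\cP-\cP$ implies $|j^+|\ll n\|w_1\|/t$ and $|j^-|\ll n$. By \eqref{eq:box} and hypothesis (2), $F\ll An^2\|w_1\|/t$.

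The same argument applies to $w_2$, with the reduced word $w_2w_0w_1$. Thus the mean squares of the last two factors in \eqref{eq:lefschetz} are $\ll An^2\|w_i\|^2/t$ for $i=1,2$. By \eqref{eq:sup} and Cauchy--Schwarz, the average in \eqref{eq:lefschetz} is
\[
\ll e^{-c_2r}An^2\,\|w_0\|\|w_1\|\|w_2\|/t .
\]
By (W2), $\|w_0\|\|w_1\|\|w_2\|\le t$, and the proposition follows.
\end{proof}

\section{Uniform gap for closed orbits}

\begin{theorem}\label{thm:general}
Let $Y\to\T^\circ$ be a finite covering space, not necessarily connected, with an action of $\Gamma$ lifting the linear action. Then the representations $L^2_0(G/\Gamma_y)$, where $y\in Y$ lies above a torsion point and $\Gamma_y$ is its stabilizer, have a uniform spectral gap.
\end{theorem}

If only a finite index subgroup $\Gamma'$ acts on a square-tiled surface $Y'$, the theorem applies to $Y=\Gamma\times_{\Gamma'}Y'$ with the vertices removed. The main work is the following proposition. Let $E_n^*\subset E_n$ be the sum of the fibers over the points of exact order $n$. Consider the Laplacian on square integrable functions $\phi:\bH\to E_n^*$ with $\phi(\gamma z)=\gamma\phi(z)$. These are the $K$-invariant vectors of the induced representation.

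\begin{proposition}\label{prop:gap}
If $V$ satisfies \eqref{eq:hyp}, there is $\delta>0$ such that for all large $n$ this Laplacian has no spectrum in $[0,\delta]$.
\end{proposition}

\begin{proof}
The spectrum below $1/4$ consists of eigenvalues. Let $\phi$ be an eigenfunction of norm one, with eigenvalue $(1-s^2)/4\le1/8$, where $0<s\le1$. Put $T=n^{7/2}$.

\medskip
\textbf{Step 1. Multiplicity, and reduction to traces.}
Let $G_n=\Gamma/\Gamma(n)$ and $\pi=\ell^2(G_n)\otimes E_n$. For points $y,y'$ of order $n$, the set $C(y,y')=\{h\in G_n:hy'=y\}$ has $n$ elements. For fixed $y'$, the map
\[
V_y\ni v\longmapsto n^{-1/2}\,\mathbf 1_{C(y,y')}\otimes v
\]
is an equivariant isometry of $E_n^*$ into $\pi$. The images for different $y'$ are orthogonal. So $\phi$ gives $|G_n|/n$ orthonormal eigenfunctions with values in $\pi$.

Let $\cF$ be the standard fundamental domain and $\cF_0=\cF\cap\{\operatorname{Im}z\le2\}$. We claim that $\int_{\cF_0}|\phi|^2\gg1$. Let $\zeta$ be a fixed cutoff function of $\operatorname{Im}z$ which is $0$ below height $1$ and $1$ above height $2$. Hardy's inequality in the cusp and the eigenvalue equation give
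\[
\tfrac14\|\zeta\phi\|^2\le\|\nabla(\zeta\phi)\|^2\le\tfrac18\|\zeta\phi\|^2+\big\||\nabla\zeta|\,\phi\big\|^2 ,
\]
which proves the claim.

Integration over the disc of radius $\log T$ multiplies each eigenfunction by a number $\gg T^{(1+s)/2}$, because the spherical function at distance $\varrho$ is $\gg e^{-(1-s)\varrho/2}$. Apply Bessel's inequality to the kernel of this operator and integrate over $\cF_0$:
\[
\frac{|G_n|}{n}\,T^{1+s}\ll\int_{\cF_0}\sum_{\gamma\in\Gamma}k_T(z,\gamma z)\tr\pi(\gamma)\,dz .
\]
The trace of $\pi(\gamma)$ is $|G_n|\tr(\gamma|E_n)$ on $\Gamma(n)$, and zero elsewhere. Therefore
\begin{equation}\label{eq:pretrace}
T^{1+s}\ll n\int_{\cF_0}\sum_{\gamma\in\Gamma(n)}k_T(z,\gamma z)\,|\tr(\gamma|E_n)|\,dz .
\end{equation}

By Lemma \ref{lem:count}(1) and \eqref{eq:kernel}, the elements of trace $2$ contribute $\ll n^3T^{1+\eps}=T^{13/7+\eps}$. All other elements are hyperbolic. We group them into $\Gamma$-conjugacy classes and enlarge $\cF_0$ to $\cF$. An element with $|\tr\gamma|=t$ moves a point at distance $\rho$ from its axis by a distance $\varrho$ with $e^{\varrho/2}\asymp t\cosh\rho$. So only classes with $t\ll T$ occur. Unfolding the sum over one class gives an integral of size
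\[
\ll\log T\int_{\cosh\rho\ll T/t}\frac{T}{t\cosh\rho}\,\cosh\rho\,d\rho\ll\frac{T^{1+\eps}}t .
\]
Thus
\begin{equation}\label{eq:geometric}
T^{1+s}\ll T^{13/7+\eps}+nT^{1+\eps}\sum_{[\gamma]\subset\Gamma(n),\ 2<t\ll T}\frac{|\tr(\gamma|E_n)|}{t} .
\end{equation}
The trivial bound $O(n^2)$ together with \eqref{eq:classes} gives $T^{2+\eps}$ on the right. We need to save a power of $T$.

\medskip
\textbf{Step 2. Exceptional classes.}
Set
\[
\eta=\min\Big(\frac1{100},\frac{c_1}{120},\frac{c_1c_2}{60}\Big),\qquad A=T^{2\eta},\qquad B=T^{1/20}.
\]
By \eqref{eq:classes} and the trivial bound, the classes with $t\le T^{1-\eta}$ contribute $\ll T^{2-\eta+\eps}$ to \eqref{eq:geometric}. Represent each remaining class by $\pm w$ with $w$ reduced. Then $T^{1-\eta}\ll\|w\|\ll T$. We discard two more kinds of classes.

First, suppose that $w$ has a run of length $a>A$. Permute $w$ cyclically so that this run comes first. By (W2), the rest of the word has norm $\ll T/a$. It lies in one of four cosets of $\Gamma(n)$ determined by $a$. By Lemma \ref{lem:count}(2), the number of these classes is
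\[
\ll T^\eps\sum_{A<a\ll T}\Big(\frac Ta+\frac{T^2}{a^2n^3}\Big)\ll\frac{T^{2-2\eta+\eps}}{n^3},
\]
where we used $T^2/n^3=T^{8/7}$.

Second, suppose that all runs have length at most $A$. Let $w_0$ be the $B$-minimal initial union of runs of $w$, and suppose it has fewer than $c_1\log B$ disjoint copies of $w_*$. By Lemma \ref{lem:deviation} there are $\ll A^2B^{2-c_1}$ choices for $w_0$. The rest of the word has norm $\ll T/B$ and lies in $\pm w_0^{-1}\Gamma(n)$. Since $T/B\ge n^3$, Lemma \ref{lem:count}(2) bounds the number of these classes by
\[
A^2B^{2-c_1}\cdot T^\eps\frac{(T/B)^2}{n^3}\le\frac{T^{2-2\eta+\eps}}{n^3}.
\]

For both kinds $t>T^{1-\eta}$. So by the trivial bound, they contribute $\ll T^{2-\eta+\eps}$ to \eqref{eq:geometric}.

\medskip
\textbf{Step 3. Typical classes.}
In each class that is left, $w$ begins with a word $w_0$ which has norm $\ll AB$ and contains at least $\frac{c_1}{20}\log T$ disjoint copies of $w_*$. Let $w_1$ be the $T^{4/9}$-minimal union of runs following $w_0$, and write $w=w_0w_1w_2$. Then $\|w_1\|\ll AT^{4/9}$. By (W2),
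\[
\|w_2\|\gg T^{1-5\eta-1/20-4/9}\ge T^{4/9}.
\]
Since $t/n^2\ll T^{3/7}$, Proposition \ref{prop:trace} applies for large $n$. It gives
\[
|\tr(\gamma|E_n)|\ll1+n^2T^{2\eta-c_1c_2/20}\ll n^2T^{-\eta}.
\]
By \eqref{eq:classes}, these classes also contribute $\ll T^{2-\eta+\eps}$. Hence $T^{1+s}\ll T^{2-\eta+\eps}$, which forces $s\le1-\eta/2$ when $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The functions on the fibers of $Y$ form a flat unitary bundle with a $\Gamma$-action. Let $V^{\rm ab}$ be the subbundle fixed by the commutator subgroup of $\pi_1(\T^\circ)$, and let $V$ be its orthogonal complement. Both are flat and $\Gamma$-invariant. A common eigenvector is fixed by commutators, so $V$ satisfies \eqref{eq:hyp}.

The permutation representation of $\Gamma$ on the points of $Y$ above torsion points of order $n$ is the sum of $E_n^*$ and the analogous space $E_n^{\rm ab}$. By Proposition \ref{prop:gap}, the representations induced from $E_n^*$ have a uniform gap for large $n$. The small values of $n$ involve only finitely many lattices $\Gamma_y$. By \S\ref{sec:gaps}, it remains to prove a uniform gap for $\Gamma$ on the orthogonal complement of the invariant vectors in $E_n^{\rm ab}$.

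The bundle $V^{\rm ab}$ consists of the functions on a quotient $Y^{\rm ab}$ of $Y$ with abelian monodromy. The loop around the puncture is a commutator. So $Y^{\rm ab}$ extends to an unramified cover of $\T$, which is a finite union of tori on which $\Gamma$ acts by affine maps. The subgroup $\Gamma_0$ fixing all points above $0$ is normal, has finite index, and acts linearly on each torus. Each rational point is thus fixed by $\Gamma_0\cap\Gamma(q)$ for some $q$.

Bourgain and Varj\'u \cite{BV} proved that for a finitely generated Zariski dense subgroup of $\Gamma$, the Cayley graphs of its reductions modulo all $q$ are expanders. So $\Gamma_0$ has a uniform gap on the complement of its fixed vectors in $E_n^{\rm ab}$. On those fixed vectors, $\Gamma$ acts through the single finite group $\Gamma/\Gamma_0$, and again there is a uniform gap.
\end{proof}

Since $E_n^*$ has no invariant vectors for large $n$, the proof also identifies the orbits. For large $n$, the $\Gamma$-orbits above points of order $n$ in $Y$ are exactly the preimages of the orbits in $Y^{\rm ab}$.

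\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $Y$ be the set of pairs consisting of a point $y\in\T^\circ$ and an isomorphism class of connected degree $d$ covers of $\T$ unramified outside $\{0,y\}$. This Hurwitz space is a finite covering space of $\T^\circ$, and $\Gamma$ acts on it by composition. The stabilizer of a point is contained in the Veech group of the corresponding surface. So for each closed orbit $\cL$ in the statement, $L^2_0(\cL)$ embeds in one of the representations of Theorem \ref{thm:general}.
\end{proof}

\section{Control over the cusp and over relative periods}

In this section $\cH$ is a connected stratum with probability measure $\mu$, and $(\cL_n,\mu_n)$ are loci in $\cH$. We first show that almost invariant functions cannot concentrate near infinity or near a smaller locus.

\begin{lemma}\label{lem:equi}
Suppose that no locus other than $\cH$ contains infinitely many of the $\cL_n$. Let $f_n\in L^2_0(\cL_n)$ be almost invariant unit vectors. Then, against bounded continuous functions,
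\[
\mu_n\to\mu,\qquad|f_n|^2\mu_n\to\mu,\qquad f_n\mu_n\to0 .
\]
\end{lemma}

\begin{proof}
Put $\rho_n=|f_n|^2\mu_n$. Take $\cM,u,b,c,t$ as in Theorem \ref{thm:EMM}, with $c<1/2$. By ergodicity, $\mu_n(\cM)=0$ for large $n$. Let $\Sigma$ be the $K$-bi-invariant probability measure on $Ka_tK$, which is invariant under inversion. The function
\[
\Delta(\x,g)=\log u(g\x)-\log u(\x)
\]
is bounded for $g\in Ka_tK$. It changes sign under $(\x,g)\mapsto(g\x,g^{-1})$, and this map preserves $\mu_n\times\Sigma$. Hence
\[
\iint\Delta\,d\rho_n\,d\Sigma=\frac12\iint\Delta(\x,g)\big(|f_n(\x)|^2-|f_n(g\x)|^2\big)\,d\mu_n\,d\Sigma\longrightarrow0 .
\]
By Jensen's inequality, $\int\Delta(\x,g)\,d\Sigma(g)\le\log(c+b/u(\x))$. It follows that
\[
\limsup_n\rho_n(\{u>b/c\})\le\frac{\log(1+b)}{\log(1/2c)},
\]
and the right side tends to zero with $c$. So the $\rho_n$ are tight, and their limit points give no mass to any proper locus. The limit points are $G$-invariant, so they equal $\mu$ by Theorem \ref{thm:EMM}. The same argument with the constant function $1$ gives $\mu_n\to\mu$.

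Finally, by Cauchy--Schwarz the measures $f_n\mu_n$ are tight, and any limit point has a density in $L^2(\mu)$. This density is invariant and has integral zero, so it vanishes.
\end{proof}

Now suppose there are at least two zeros. Pass to the finite cover on which they are labeled, and fix one of them. For $v\in\R^2$, let $\tau_v$ be the partially defined map which moves this zero along the segment from $0$ to $v$, keeping the absolute periods and the other zeros fixed. Its domain $D_v$ is open, its inverse is $\tau_{-v}$, and $g\tau_v=\tau_{gv}g$. On a compact set, the maps $\tau_v$ are defined for all small $v$ and satisfy $\tau_v\tau_{v'}=\tau_{v+v'}$.

\begin{lemma}\label{lem:rel}
Suppose that each $\mu_n$ is preserved by all the maps $\tau_v$. Let $f_n\in L^2(\mu_n)$ be almost invariant unit vectors such that the measures $|f_n|^2\mu_n$ are tight. Then for each $v$,
\[
e_n(v):=\|f_n\circ\tau_v-f_n\|_{L^2(D_v,\mu_n)}\longrightarrow0 .
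\]
\end{lemma}

\begin{proof}
We have $|e_n(gv)-e_n(v)|\le2\|f_n\circ g-f_n\|$, and $G$ is transitive on $\R^2\sm\{0\}$. So if the lemma fails, then along a subsequence there is $\eps_0>0$ with $\liminf e_n(v)\ge\eps_0$ for \emph{all} $v\ne0$. Given $\delta>0$, choose a compact set $\Omega$ such that $h_n=f_n\mathbf 1_\Omega$ satisfies $\|f_n-h_n\|\le\delta$ for all $n$.

Let $h\in L^2(\mu_n)$ be supported in $\Omega\cup L^{-1}\Omega\cup R^{-1}\Omega$. Let $\psi\in C_c^\infty(\R^2)$ have $L^2$ norm one, with support small enough in terms of $\Omega$. Put $\Phi(\x,v)=\psi(v)h(\tau_v\x)$, and put $\Phi=0$ where this is undefined. Then $h\mapsto\Phi$ is an isometry into $L^2(\mu_n\times dv)$. Take the Fourier transform in $v$, and let $\sigma[h,\psi]$ be the measure on $\R^2$ with density $\int|\widehat\Phi(\x,\xi)|^2d\mu_n(\x)$. The local group law gives
\begin{equation}\label{eq:fourier}
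\int e^{2\pi i\xi\cdot v}\,d\sigma[h,\psi](\xi)=\langle h\circ\tau_v,h\rangle\int\psi(v'+v)\overline{\psi(v')}\,dv' .
\end{equation}
These measures have three properties:
\begin{enumerate}
\item $\|\sigma[h,\psi]-\sigma[h',\psi]\|\le(\|h\|+\|h'\|)\,\|h-h'\|$ in total variation;
\item $\sigma[h_n\circ g,\psi\circ g]=g^{\mathsf T}_*\sigma[h_n,\psi]$ for $g\in\{L,R\}$;
\item $\sigma[h,\psi]*|\widehat{\psi'}|^2=\sigma[h,\psi']*|\widehat\psi|^2$.
\end{enumerate}
The first follows from the isometry, the second from $g\tau_v=\tau_{gv}g$, and the third from \eqref{eq:fourier}.

Compactify $\R^2$ by the circle of directions. Pass to a subsequence along which all the measures below converge, and let $\beta$ be the part of $\lim\sigma[h_n,\psi]$ on this circle. Convolution with a fixed probability measure does not affect this part of a limit. So by (3), the measures $\sigma[h_n,\psi\circ g]$ give the same $\beta$. By (1) and (2),
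\[
\|g^{\mathsf T}_*\beta-\beta\|\le2\limsup_n\|h_n\circ g-h_n\|\le4\delta\qquad(g=L,R).
\]
No probability measure on the circle is invariant under both $L$ and $R$. By compactness, the mass of any positive measure is therefore at most an absolute constant times the larger of these two differences. Thus $\|\beta\|\ll\delta$.

Now \eqref{eq:fourier} gives
\[
\limsup_{v\to0}\,\limsup_n\|h_n\circ\tau_v-h_n\|^2\le4\|\beta\|\ll\delta .
\]
Hence $\eps_0\ll\sqrt\delta+\delta$, which is false for small $\delta$.
\end{proof}

\section{Uniform gap for torus covers and eigenform loci}

We now prove Theorem \ref{thm:rel}. The argument has four steps. We describe the loci in terms of periods, show that almost invariant functions are asymptotically constant on fibers of the period map, push them down, and compare with a homogeneous space.

\medskip
\textbf{Step 1. Periods and closed orbits.}
Let $\cH$ be the principal stratum in genus $\gen$. Let $\widetilde\cH$ be its cover by surfaces with a symplectic homology basis, on which $\Lambda=\Sp_{2\gen}(\Z)$ acts. Put $S=\Sp_{2\gen}(\R)$ and
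\[
Z=\{(x,y)\in\R^{2\gen}\times\R^{2\gen}:\langle x,y\rangle=1\}=S/\Sp_{2\gen-2}(\R).
\]
The real and imaginary parts of the absolute periods define a submersion $\Per:\widetilde\cH\to Z$, equivariant under $\Lambda\times G$. Its fibers carry Lebesgue measures $\ell_z$, given by the positions of the zeros, and these measures are $\Lambda\times G$-equivariant. The measure $\mu$ lifts to $\int\ell_z\,d\nu(z)$ for an $S$-invariant measure $\nu$ on $Z$.

We use the following result of \cite[Thm.~1.2]{CDF}, in which nonemptiness is Haupt's theorem. Suppose that the periods of $z\in Z$ do not form a lattice in $\C$, or that they form one of covolume at most $1/3$. Then the marked holomorphic one-forms with period $z$ form a nonempty connected complex manifold. The forms with a multiple zero are a proper analytic subset of it, so $\Per^{-1}(z)$ is nonempty and connected as well. In particular $Z'=\Per(\widetilde\cH)$ is open, invariant and of full measure.

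Call a symplectic plane $P\subset\R^{2\gen}$ \emph{special} in either of two cases:
\begin{enumerate}
\item $P$ is rational, and a basis of $P\cap\Z^{2\gen}$ has intersection number $\pm d$ with $d\ge3$;
\item $\gen=2$, and $P$ is an eigenspace of a self-adjoint integral matrix with irrational real eigenvalues.
\end{enumerate}
Let $Z_P\subset Z$ be the set of pairs spanning a plane in $\Lambda P$, and let $\cL_P$ be the image of $\Per^{-1}(Z_P)$ in $\cH$. Up to the single locus $\cE_4$, which has a gap by \cite{AG}, the $\cL_P$ are the loci in Theorem \ref{thm:rel}. They are connected, by the result just quoted. The measure of $\cL_P$ lifts to $\int\ell_z\,d\nu_P(z)$, where $\nu_P$ is a constant multiple of the sum of the Haar measures on the $G$-orbits in $Z_P$. In particular it is preserved by the maps $\tau_v$.

Let $H=G\times\Sp_{2\gen-2}(\R)\subset S$. The preimage of $Z_P$ in $S$ projects to a closed $H$-orbit $\cO_P\subset\Lambda\backslash S$ of finite volume. The measure $\nu_P$, combined with a fixed Haar measure on $\Sp_{2\gen-2}(\R)$, gives an $H$-invariant measure $m_P$ on $\cO_P$. In the same way $\nu$ gives a finite invariant measure $m$ on $\Lambda\backslash S$. We need two known facts about these orbits.

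First, the stabilizer of $P$ contains a product of congruence subgroups of $\SL_2$ and $\Sp_{2\gen-2}$ in case (1), and a congruence Hilbert modular group in case (2). By the bounds of Selberg \cite{Se} and Gelbart--Jacquet \cite{GJ}, and by property (T) when $\gen\ge3$, the $H$-representations $L^2_0(\cO_P)$ have a uniform gap. So there are a compact $Q\subset H$ and a constant $C$, independent of $P$, such that
\begin{equation}\label{eq:tau}
\|F-\operatorname{mean}F\|^2\le C\int_Q\|F(\cdot\,h)-F\|^2\,dh\qquad\text{for all }F\in L^2(\cO_P,m_P).
\end{equation}

Second, $H$ is a maximal connected subgroup of $S$, has finite index in its normalizer, and lies in no proper parabolic subgroup. By the theorems of Dani--Margulis \cite{DM} and Mozes--Shah \cite{MS}, any sequence of distinct orbits $\cO_{P_n}$ equidistributes in $\Lambda\backslash S$. Since $\Per$ is open, the loci $\cL_{P_n}$ then become dense in $\cH$.

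Suppose now that the theorem fails. Each individual locus has a gap \cite{AG}. So there are distinct loci $\cL_n=\cL_{P_n}$ and almost invariant unit vectors $f_n\in L^2_0(\cL_n)$. By the second fact, Lemma \ref{lem:equi} applies, and hence so does Lemma \ref{lem:rel}. We lift $\mu_n$ and $f_n$ to $\widetilde\cH$, and write $\nu_n,m_n,\cO_n$ for the objects attached to $P_n$. Below, convergence of measures is against continuous functions of compact support. Since $\mu_n\to\mu$, we have $\nu_n\to\nu$ on $Z'$.

\medskip
\textbf{Step 2. Asymptotic constancy on fibers.}
On the fiber product
\[
W=\{(\x,\x')\in\widetilde\cH\times\widetilde\cH:\Per\x=\Per\x'\}
\]
consider the measures $\omega_n=\int\ell_z\otimes\ell_z\,d\nu_n(z)$ and $\omega=\int\ell_z\otimes\ell_z\,d\nu(z)$. We claim that
\begin{equation}\label{eq:fiber}
\theta_n:=|f_n(\x)-f_n(\x')|^2\,\omega_n\longrightarrow0 .
\end{equation}

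Call a pair in $W$ \emph{linked} if it has a neighborhood whose $\theta_n$-measure tends to zero. We work in product charts $U\times B$, where $U\subset Z$ is open and $B$ is a box of positions of the zeros. Apply Lemma \ref{lem:rel} to one zero at a time. It shows that $f_n(z,b+v)-f_n(z,b)\to0$ in $L^2(\nu_n\times db)$ on a smaller chart, for each small displacement $v$ of the zeros. Integrating over $v$, dominated convergence shows that all pairs near the diagonal are linked.

Linkedness is symmetric. It is also transitive. Indeed, if $(\x,\x')$ and $(\x',\x'')$ are linked, choose the two neighborhoods of the form $U\times B\times B'$ and $U\times B'\times B''$, and use the triangle inequality in $L^2(U\times B\times B'\times B'')$. So linkedness is an equivalence relation with open classes on each fiber, and any two points of a connected fiber are linked.

By Step 1, the linked pairs thus form an open set of full $\omega$-measure. Every limit point of $(\theta_n)$ vanishes on this set. On the other hand
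\[
\theta_n\le2\big(|f_n(\x)|^2+|f_n(\x')|^2\big)\omega_n\longrightarrow4\omega
\]
by Lemma \ref{lem:equi}, so every limit point is absolutely continuous with respect to $\omega$. This proves \eqref{eq:fiber}.

\medskip
\textbf{Step 3. Descent to periods.}
Using a partition of unity on $Z'$, choose a continuous function $\varphi\ge0$ on $\widetilde\cH$ whose support is proper over $Z'$, and such that $\int\varphi\,d\ell_z=1$ for all $z\in Z'$. Define
\[
\bar f_n(z)=\int\varphi f_n\,d\ell_z .
\]
By \eqref{eq:fiber} and Cauchy--Schwarz, the $L^2(\mu_n)$ norm of $f_n-\bar f_n\circ\Per$ on any compact subset of $\widetilde\cH$ tends to zero. So the properties of $f_n$ pass to $\bar f_n$.

Regard $\bar f_n$ as a function on the preimage $S'$ of $Z'$ in $S$, and lift $m_n$ and $m$ to $S$. The function $\bar f_n$ is exactly invariant under right multiplication by $\Sp_{2\gen-2}(\R)$. On $S'$ we get
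\begin{equation}\label{eq:limits}
m_n\to m,\qquad|\bar f_n|^2m_n\to m,\qquad\bar f_nm_n\to0 .
\end{equation}
Moreover $f_n$ is $\Lambda$-invariant and almost $G$-invariant. So for each $\gamma\in\Lambda$ and $h\in H$,
\begin{equation}\label{eq:almost}
\bar f_n(\gamma\,\cdot\,h)-\bar f_n\longrightarrow0\quad\text{in $L^2(m_n)$ on compact subsets of $S'$.}
\end{equation}

\medskip
\textbf{Step 4. Comparison with the homogeneous space.}
Let $m_0$ be the total mass of $m$ on $\Lambda\backslash S$, and let $\delta>0$. Since $S'$ is open, invariant and of full measure, there is a nonnegative $\alpha\in C_c(S')$ such that $\bar\alpha=\sum_{\gamma\in\Lambda}\alpha(\gamma\,\cdot)$ satisfies
\[
0\le\bar\alpha\le1,\qquad\int_{\Lambda\backslash S}(1-\bar\alpha)\,dm\le\delta .
\]
Define functions on $\cO_n$ by
\[
F_n=\sum_{\gamma\in\Lambda}(\alpha\bar f_n)(\gamma\,\cdot).
\]
They are supported in a fixed compact subset of $\Lambda\backslash S'$. On a compact subset of $S'$ only finitely many terms are nonzero, so \eqref{eq:almost} gives $F_n-\bar\alpha\bar f_n\to0$ in $L^2(m_n)$ there. Together with \eqref{eq:limits} and \eqref{eq:almost}, this yields
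\[
\int F_n\,dm_n\to0,\qquad\|F_n\|^2\to\int\bar\alpha^2\,dm\ge m_0-2\delta,
\]
and, for each $h\in H$,
\[
\|F_n(\cdot\,h)-F_n\|^2\to\int|\bar\alpha(\cdot\,h)-\bar\alpha|^2\,dm\le2\delta .
\]
By \eqref{eq:limits} we have $\liminf m_n(\cO_n)\ge m_0$, so the norm of the mean of $F_n$ tends to zero. Now \eqref{eq:tau} and dominated convergence in $h$ give
\[
m_0-2\delta\le2C\operatorname{vol}(Q)\,\delta .
\]
This is false for small $\delta$, and Theorem \ref{thm:rel} is proved. \qed

\begin{proof}[Proof of Corollaries \ref{cor:genus2} and \ref{cor:count}]
By \cite{Mc3}, a locus in genus two is a stratum, an eigenform locus $\cE_D$, or a closed orbit. By Theorem \ref{thm:rel} and \cite{AGY}, the first two kinds have a uniform gap. By \cite{Mc1,Mc2}, there are finitely many closed orbits of each discriminant $D$, apart from the orbits in $\cH(1,1)$ with $D=d^2$. The latter are generated by degree $d$ covers of $\T$ which are unramified outside the origin and one rational point, so Theorem \ref{thm:closed} applies to them. This proves Corollary \ref{cor:genus2}.

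Corollary \ref{cor:count} follows by inserting the uniform gaps into \eqref{eq:count}. On a closed orbit, \eqref{eq:count} holds at every point, because $g$ is arbitrary.
\end{proof}

\begin{thebibliography}{BLRS}

\bibitem[AG]{AG} A.~Avila and S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem[AGY]{AGY} A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[BLRS]{BLRS} J.~Berstel, A.~Lauve, C.~Reutenauer and F.~Saliola, \emph{Combinatorics on words: Christoffel words and repetitions in words}, CRM Monograph Series 27, AMS, 2009.

\bibitem[BV]{BV} J.~Bourgain and P.~Varj\'u, \emph{Expansion in $\SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. 188 (2012).

\bibitem[BS]{BS} A.~Bufetov and B.~Solomyak, \emph{A spectral cocycle for substitution systems and translation flows}, J. Anal. Math. 141 (2020).

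\bibitem[Bu]{Bu} M.~Burger, \emph{Kazhdan constants for $\SL(3,\Z)$}, J. Reine Angew. Math. 413 (1991).

\bibitem[CDF]{CDF} G.~Calsamiglia, B.~Deroin and S.~Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. 33 (2023).

\bibitem[CF]{CF} T.~Cusick and M.~Flahive, \emph{The Markoff and Lagrange spectra}, AMS, 1989.

\bibitem[DM]{DM} S.~G.~Dani and G.~Margulis, \emph{Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).

\bibitem[Du]{Du} E.~Duryev, \emph{Teichm\"uller curves in genus two: square-tiled surfaces and modular curves}, arXiv:1905.09312.

\bibitem[EMa]{EMa} A.~Eskin and H.~Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[EMi]{EMi} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

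\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fo]{Fo} G.~Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022).

\bibitem[FM]{FM} \'E.~Fouvry and C.~Mauduit, \emph{Sommes des chiffres et nombres presque premiers}, Math. Ann. 305 (1996).

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[Ge]{Ge} P.~G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem[Hu]{Hu} S.~Husseini, \emph{Generalized Lefschetz numbers}, Trans. Amer. Math. Soc. 272 (1982).

\bibitem[JM]{JM} L.~Jeffreys and C.~Matheus, \emph{Non-planarity of $\SL(2,\Z)$-orbits of origamis in $\cH(2)$}, Bull. Lond. Math. Soc. 55 (2023).

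\bibitem[JS]{JS} C.~Judge and J.~Southerland, \emph{Affine mappings of translation surfaces: shrinking targets and Diophantine properties}, arXiv:2601.02541.

\bibitem[Mag]{Mag} M.~Magee, \emph{On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, Compos. Math. 155 (2019).

\bibitem[Mar]{Mar} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MW]{MW} C.~Matheus and G.~Weitze-Schmith\"usen, \emph{Explicit Teichm\"uller curves with complementary series}, Bull. Soc. Math. France 141 (2013).

\bibitem[Mc1]{Mc1} C.~McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).

\bibitem[Mc2]{Mc2} C.~McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. 165 (2006).

\bibitem[Mc3]{Mc3} C.~McMullen, \emph{Dynamics of $\SL_2(\R)$ over moduli space in genus two}, Ann. of Math. 165 (2007).

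\bibitem[Mc4]{Mc4} C.~McMullen, \emph{Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. 163 (2014).

\bibitem[MS]{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[NRW]{NRW} A.~Nevo, R.~R\"uhr and B.~Weiss, \emph{Effective counting on translation surfaces}, Adv. Math. 360 (2020).

\bibitem[SX]{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[Se]{Se} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. VIII, AMS, 1965.

\end{thebibliography}

\end{document}
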